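\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, mathrsfs, enumerate, stmaryrd}
\usepackage[colorlinks=true, linkcolor=black, citecolor=black, urlcolor=black]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Ct}{\widetilde{C}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\qq}{\mathbf{q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Inv}{Inv}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem*{Fthm}{Factorization theorem}
\newtheorem*{VBthm}{VB theorem}
\newtheorem*{VBcor}{VB corollary}
\newtheorem*{Cex}{Counterexample}
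\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}

\begin{document}

\title[Factorization without rationality]{On factorization and vector bundles of conformal blocks without rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Coinvariants of a rational, $C_2$-cofinite vertex operator algebra are known to factor at nodal curves and to form vector bundles. We replace these two hypotheses by a consequence of either one, that the conformal vector is algebraic in Zhu's algebra, and show that the sewing map is invertible up to a sharp power of the smoothing parameters. For an arbitrary vertex operator algebra, we determine exactly when the targets of the sewing maps are the fibers of a vector bundle on the moduli space of stable curves. This is always so in the $C_2$-cofinite case. The change of fibers cannot be avoided: for a triplet algebra, even the sheaf of conformal blocks is not locally free.
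\end{abstract}

\maketitle

A vertex operator algebra $V$ and $n$ of its modules determine a sheaf of coinvariants $\VV(V;M^\bullet)$ on $\Mb_{g,n}$, whose dual is the sheaf of conformal blocks. For $V$ rational and $C_2$-cofinite, Damiolini, Gibney, and Tarasca \cite{DGT24} showed that the fiber at a nodal curve is computed on the normalization, by inserting the sum of $W\otimes W'$ over the simple modules $W$. They deduced that the sheaf is a vector bundle. Without rationality, both conclusions can fail \cite{Zha}. The purpose of this paper is to find what replaces them.

Some notation is needed to state the results. Throughout, $V$ is $\NN$-graded with $V_0=\CC\one$. Let $(C,P_\bullet,t_\bullet)$ be a stable pointed coordinatized curve with $k$ nodes, and let $\Ct$ be its normalization. Formal coordinates at the preimages of the nodes determine a smoothing $\Cc$ of $C$ over $R=\CC\llbracket q_1,\dots,q_k\rrbracket$. We write $\widehat{\VV}(V;M^\bullet)_{\Cc}$ for the completed coinvariants of this family, and we put $\qq=q_1\cdots q_k$.

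We say that $\omega$ is \emph{algebraic} if the conformal vector satisfies a nonzero polynomial in Zhu's algebra $A(V)$. This holds if $V$ is rational, and also if $V$ is $C_2$-cofinite, as in each case $A(V)$ is finite-dimensional. The role of $\bigoplus W\otimes W'$ is then played by a bimodule $\EE$, which consists of the maps between generalized weight spaces that are natural in the module. It has distinguished idempotents $e_0,e_1,\dots$. The size of the error is governed by an integer $\delta\geq 0$, the \emph{width} of $V$ (\S\ref{sec:width}). For $C_2$-cofinite $V$, this is the largest difference between the conformal dimensions of two simple modules in one block.

\begin{Fthm}[Theorem \ref{thm:fact}]
Assume that $\omega$ is algebraic, and let $M^1,\dots,M^n$ be admissible $V$-modules. The rule $u\mapsto\sum_{d\in\NN^k}u\otimes e_{d_1}\otimes\dots\otimes e_{d_k}\,q^d$ defines an $R$-linear map
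\[
\Psi\colon \widehat{\VV}(V;M^\bullet)_{\Cc}\longrightarrow \VV\big(V;M^\bullet\otimes\EE^{\otimes k}\big)_{\Ct}\llbracket q_1,\dots,q_k\rrbracket,
\]
and there is an $R$-linear map $\Theta$ in the opposite direction with
\[
\Psi\Theta=\qq^{\,\delta}\qquad\text{and}\qquad\Theta\Psi=\qq^{\,\delta}.
\]
For no such $V$ can the exponent $\delta$ be lowered.
\end{Fthm}

For rational $V$ one has $\delta=0$ and $\EE=\bigoplus W\otimes W'$. Then $\Psi$ is the sewing isomorphism of \cite[Thm 8.5.1]{DGT24}, and its value at $q=0$ is the factorization isomorphism of \cite[Thm 7.0.1]{DGT24}. In general, the theorem bounds the torsion in the sheaf of coinvariants along the smoothing, uniformly in the curve and the modules. Nothing in it is assumed to be finite-dimensional.

The theorem suggests that the right space to attach to $C$ is the one in the target of $\Psi$. For an arbitrary $V$, the bimodule $\EE$ becomes an inverse system $\EE^\alpha$ (\S\ref{sec:E}), and we define the \emph{logarithmic coinvariants}
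\[
\VV^{\log}(V;M^\bullet)_C:=\varprojlim_\alpha\,\VV\big(V;M^\bullet\otimes(\EE^\alpha)^{\otimes k}\big)_{\Ct}.
\]
At a smooth curve these are the usual coinvariants. Let $j\colon\mathcal M_{g,n}\to\Mb_{g,n}$ be the inclusion. We say that $\VV=\VV(V;M^\bullet)$ has \emph{bounded poles} if its image in $j_*j^*\VV$ is coherent. The next result makes no finiteness or semisimplicity assumption on $V$.

\begin{VBthm}[\S\ref{sec:VB}]
For finitely generated admissible $V$-modules $M^i$, the following are equivalent:
\begin{enumerate}[(a)]
\item $\VV$ has bounded poles;
\item $j^*\VV$ is a vector bundle of finite rank, equal to $\dim\VV^{\log}(V;M^\bullet)_C$ for every curve $C$ with one node;
\item $j^*\VV$ extends to a vector bundle of finite rank on $\Mb_{g,n}$ whose fiber at every stable curve $C$ is isomorphic to $\VV^{\log}(V;M^\bullet)_C$.
\end{enumerate}
When they hold, one can take Deligne's canonical extension in (c), with its fibers identified by sewing.
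\end{VBthm}

\begin{VBcor}[\S\ref{sec:bounded}]
Logarithmic coinvariants form a vector bundle on $\Mb_{g,n}$ for all finitely generated admissible modules over a $C_2$-cofinite $V$, and on $\Mb_{0,n}$ for all $C_1$-cofinite admissible modules over any $V$.
\end{VBcor}

The statement one would like best is that no new fibers are needed: that for $C_2$-cofinite $V$ the sheaves of conformal blocks of \cite{DGT24} are themselves vector bundles. This is true outside codimension three, since they are reflexive. We show that it is false in codimension three.

\begin{Cex}[Theorem \ref{thm:cex}]
The triplet algebra $\mathcal W(2)$ has a sheaf of conformal blocks of rank two on $\Mb_{0,6}$ which is not locally free. No change in the chiral Lie algebras of nodal curves turns the corresponding sheaf of coinvariants into a vector bundle.
\end{Cex}

\subsection{History of factorization and sewing}
Sewing by the element $\sum e_dq^d$ goes back to Tsuchiya, Ueno, and Yamada \cite{TUY}, and was carried over to rational vertex algebras in \cite{NT,DGT24}. Damiolini, Gibney, and Krashen expressed coinvariants at a nodal curve through the mode transition algebra \cite{DGK22}. They proved a sewing theorem when this algebra has strong identity elements, and showed that for triplet algebras it does not \cite{DGK25}. See \cite{AL,Gri,Liu} for later work along these lines. The case $\delta=0$ of our factorization theorem is close to these results, and our contribution is the case $\delta>0$.

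On smooth curves, Gui and Zhang proved an analytic sewing-factorization theorem for all $C_2$-cofinite $V$ \cite{GZ3}. In their work $\EE$ appears as the end $\int_X X\otimes X'$. For such $V$, the equality of dimensions contained in the VB corollary follows from their theorem. In genus zero, the analytic counterpart is Huang's associativity theorem for $C_1$-cofinite modules \cite{Hua}. Our proofs are algebraic and use neither result. What is new is the comparison, with a sharp exponent, to the sheaves of \cite{DGT24} along the boundary, the removal of the cofiniteness hypotheses, the criterion in the VB theorem, and the counterexample.

Zhang showed that for triplet algebras the dimension of the coinvariants jumps along a boundary divisor \cite{Zha}. Such a jump is caused by torsion, so it says nothing about the dual sheaf. He left open whether a modified definition at nodal curves could restore constant rank. By our results it can, provided that the new spaces are not required to be quotients of $M^\bullet$.

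\subsection{History of coherence}
Sheaves of coinvariants are coherent when $V$ is $C_2$-cofinite \cite{DGK22}. Rationality implies $C_2$-cofiniteness when $V$ is finitely strongly generated \cite{DGRZ} or unitary \cite{DRXZ}. The general implication is open, and we do not prove that rationality alone forces bounded poles.

\section{Background}

We follow the conventions of \cite[\S1]{DGT24}.

\subsection{Modes and discrete modules}
For homogeneous $a\in V$, put $a_n:=a_{(\deg a-1+n)}$, and extend this notation linearly in $a$. Thus $a_n$ lowers degrees by $n$. For a weak module $X$, let $\Omega_N(X)$ be the space of vectors killed by all $a_n$ with $n>N$. We call $X$ \emph{discrete} if it is the union of the $\Omega_N(X)$.

By the formula in \cite[Prop.~4.5.7]{LL}, given $a,b\in V$ and integers $m,n,N$, there is $c\in V$ such that
\begin{equation}\label{eq:assoc}
a_mb_nx=c_{m+n}x\qquad\text{for every weak module $X$ and every $x\in\Omega_N(X)$.}
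\end{equation}
In particular, $b_n\Omega_N(X)\subset\Omega_{N-n}(X)$.

\subsection{Bimodules}
Let $\gamma=e^{L_1}(-1)^{L_0}$. The involution $\vartheta$ of \cite{DGT24} is given by $\vartheta(a_n)=-(\gamma a)_{-n}$. We let modes act on the right of any weak module by
\[
x\,a_n:=-\vartheta(a_n)\,x .
\]
The contragredient $X'$ of an admissible module $X$ is then characterized by $\langle a_n\psi,x\rangle=\langle\psi,xa_n\rangle$. A \emph{bimodule} is a vector space with two commuting structures of discrete module, the first written on the left and the second on the right. A \emph{$k$-fold bimodule} has $k$ commuting bimodule structures, whose modes we denote by $a^i_n$ for $1\le i\le k$.

\subsection{Coinvariants on the normalization}\label{sec:coinv}
Let $Q_\bullet=(Q^i_\pm)$ be the preimages in $\Ct$ of the nodes, with formal coordinates $s^i_\pm$. As in \cite[\S4]{DGT24}, we add marked points carrying the module $V$ until $C\setminus P_\bullet$ is affine. Our statements hold for every choice of these points and of the coordinates.

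Let $\Vv$ be the sheaf of vertex algebras, and set $U=\Ct\setminus(P_\bullet\sqcup Q_\bullet)$ and $\Gamma=\mathrm H^0(U,\Vv\otimes\omega_U)$. The chiral Lie algebra of $U$ is a quotient of $\Gamma$. A section $\sigma\in\Gamma$ has an expansion $\sigma_p\in\Gamma_p:=V\otimes\CC(\!(s)\!)ds$ at each puncture $p$ with coordinate $s$, and $a\otimes s^mds$ acts on modules as $a_{(m)}$. For a $k$-fold bimodule $Y$, put
\[
\VV(V;M^\bullet\otimes Y)_{\Ct}:=(M^\bullet\otimes Y)/\Gamma(M^\bullet\otimes Y),
\]
where the two module structures of index $i$ are attached to $Q^i_+$ and $Q^i_-$.

For $N\in\ZZ$, let $\Gamma_Q^N=\bigoplus_l V_l\otimes s^{l-1+N}\CC\llbracket s\rrbracket ds$, and let $\Gamma^N$ consist of those $\sigma$ with $\sigma_Q\in\Gamma^N_Q$ for all $Q\in Q_\bullet$. Since $\Ct\setminus P_\bullet$ is affine and $\Vv$ is a union of vector bundles $\Vv_{\le l}$, expansion gives an isomorphism
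\begin{equation}\label{eq:RR}
\Gamma/\Gamma^N\cong\bigoplus_{Q\in Q_\bullet}\Gamma_Q/\Gamma_Q^N .
\end{equation}

\subsection{Formal smoothings}\label{sec:smoothing}
Let $R_m=R/(q_1^m,\dots,q_k^m)$, and let $\Cc_m$ be the restriction of $\Cc$ to $R_m$. The family $\Cc_m$ is trivial away from the nodes, and is given by $s^i_+s^i_-=q_i$ at the $i$th node. By \cite[\S\S8.2--8.3]{DGT24}, its chiral Lie algebra is represented by those $\sigma\in\Gamma\otimes R_m$ whose expansion at each pair $(Q^i_+,Q^i_-)$ is a series in the elements
\begin{equation}\label{eq:node}
\big(a_n,\ q_i^n\vartheta(a_n)\big)\quad\text{and}\quad\big(q_i^na_{-n},\ \vartheta(a_{-n})\big),\qquad a\in V,\ n\ge0 .
\end{equation}
We put $\widehat\VV(V;M^\bullet)_\Cc=\varprojlim_m\VV(V;M^\bullet)_{\Cc_m}$. Coinvariants commute with base change \cite[\S4.1]{DGK25}.

\subsection{The connection}\label{sec:conn}
The sheaf $\VV$ is defined on the moduli space $\overline{\mathcal J}{}^\times_{g,n}$ of stable curves with nonzero $1$-jets of coordinates at the marked points. The gradings of the $M^i$ make it $\mathbb G_m^n$-equivariant, and so it descends to $\Mb_{g,n}$ \cite[\S8.7]{DGT24}.

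We use the following facts from \cite{DGT21}. Over smooth curves, $\VV$ has an equivariant projectively flat connection on $\overline{\mathcal J}{}^\times_{g,n}$. Each local generator of the Hodge line bundle lifts it to a flat connection $\nabla$, and two such lifts differ by a regular scalar $1$-form. To compute $\nabla_\xi$, lift the vector field $\xi$ to the complement of the marked points in the family of curves, and write the lift as $\xi+\ell_i(t_i)\partial_{t_i}$ near $P_i$. Up to a scalar function,
\begin{equation}\label{eq:conn}
\nabla_\xi=\xi+\textstyle\sum_i\ell_i(t_i)\partial_{t_i},
\end{equation}
where $-t_i^{p+1}\partial_{t_i}$ acts on $M^i$ as $L_p$. If $\xi$ is tangent to the boundary, then $\nabla_\xi$ has regular coefficients, so it preserves the image of $\VV$ in $j_*j^*\VV$.

\section{The bimodule $\EE$}

For $C_2$-cofinite $V$, the algebra constructed here and its Morita theory go back to Matsuo, Nagatomo, and Tsuchiya \cite{MNT}.

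\subsection{Definition and properties}\label{sec:E}
Let $\alpha=(\Lambda,\nu)$, where $\Lambda\subset\CC$ is finite and $\nu\ge1$. Let $\mathcal C_\alpha$ be the category of weak modules of the form
\[
X=\bigoplus_{\lambda\in\Lambda+\NN}X_\lambda,\qquad X_\lambda=\ker(L_0-\lambda)^\nu .
\]
Its objects are admissible, and it is closed under contragredients. For $n=\mu-\lambda\in\ZZ$, let $\EE^\alpha_{\lambda,\mu}$ be the quotient of $V$ by the space of those $a$ with $a_nX_\mu=0$ for all $X\in\mathcal C_\alpha$. We view its elements as natural maps $X_\mu\to X_\lambda$, and extend them by zero to the other weight spaces. Put $\EE^\alpha=\bigoplus\EE^\alpha_{\lambda,\mu}$, and let $\epsilon_\lambda\in\EE^\alpha_{\lambda,\lambda}$ be the class of $\one$, that is, the projection onto $X_\lambda$.

We order the indices $\alpha$ by inclusion of the categories $\mathcal C_\alpha$. The $\EE^\alpha$ then form an inverse system with surjective maps.

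\begin{lemma}\label{lem:E}
\begin{enumerate}[(i)]
\item Composition makes $\EE^\alpha$ an associative algebra, and composition with modes makes it a bimodule.
\item Every $X\in\mathcal C_\alpha$ is a left $\EE^\alpha$-module through the left action of modes, and a right $\EE^\alpha$-module through the right action.
\item Every linear map $X_\mu\to X_\lambda$ which is natural in $X\in\mathcal C_\alpha$ lies in $\EE^\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
One has $X_\mu\subset\Omega_N(X)$ with $N$ independent of $X$. By \eqref{eq:assoc}, $\EE^\alpha$ is therefore closed under the compositions in (i). The maps $y\mapsto yx$, for $x\in X\in\mathcal C_\alpha$, are jointly injective and respect the left action. The maps $y\mapsto\psi\circ y\in X'$, for $\psi\in X'$, are jointly injective and respect the right action. Hence both actions satisfy the module axioms, and they are discrete because the weights are bounded below. In (ii), the left action is given by the definition, and the right action is the transpose of the left action on $X'$.

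For (iii), let $T$ be a natural map. The left module $\EE^\alpha\epsilon_\mu$ lies in $\mathcal C_\alpha$. Naturality for $y\mapsto yx$ gives $T(x)=T(\epsilon_\mu)x$ for all $x\in X_\mu$.
\end{proof}

\begin{lemma}\label{lem:balanced}
Let $Z$ be a $k$-fold bimodule. Sending $F$ to the elements $\phi_\lambda=F(\epsilon_{\lambda_1}\otimes\dots\otimes\epsilon_{\lambda_k})$ identifies the homomorphisms $F\colon(\EE^\alpha)^{\otimes k}\to Z$ with the families $(\phi_\lambda)_{\lambda\in\CC^k}$ in $Z$ which vanish outside $(\Lambda+\NN)^k$ and satisfy
\begin{equation}\label{eq:balanced}
(L^i_0-\lambda_i)^\nu\phi_\lambda=0,\qquad a^i_n\phi_\lambda=\phi_{\lambda-n1_i}\,a^i_n
\end{equation}
for all $i$, $a$, and $n\in\ZZ$. Here $1_i$ is the $i$th standard basis vector.
\end{lemma}

\begin{proof}
The $\epsilon_\lambda$ satisfy these relations and generate $\EE^\alpha$. Conversely, take such a family. By \eqref{eq:assoc}, the module generated by $\phi_\lambda$ under the $i$th left action is spanned by the vectors $a^i_n\phi_\lambda$. By \eqref{eq:balanced}, such a vector is killed by $(L^i_0-\lambda_i+n)^\nu$, and it vanishes unless $\lambda_i-n\in\Lambda+\NN$. So this module lies in $\mathcal C_\alpha$. As the $k$ actions commute, the formula
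\[
F(y_1\otimes\dots\otimes y_k)=y_1\cdots y_k\,\phi_\lambda,\qquad y_i\in\EE^\alpha\epsilon_{\lambda_i},
\]
defines a map which respects the left actions. The second relation in \eqref{eq:balanced} says that it respects the right actions.
\end{proof}

\subsection{The width}\label{sec:width}
In this subsection $\omega$ is algebraic, with minimal polynomial $f$.

\begin{lemma}\label{lem:alg}
Let $\Lambda$ be the set of roots of $f$, and let $\nu=\deg f$. Then every discrete module lies in $\mathcal C_{(\Lambda,\nu)}$.
\end{lemma}

\begin{proof}
The space $\Omega_0(X)$ is an $A(V)$-module on which $\omega$ acts as $L_0$ \cite{Zhu,DLM}. For $x\in\Omega_N(X)$ we have $a_Nx\in\Omega_0(X)$, hence $a_Nf(L_0-N)x=f(L_0)a_Nx=0$. Thus $f(L_0-N)$ maps $\Omega_N(X)$ into $\Omega_{N-1}(X)$. Since $\Omega_{-1}(X)=0$, the product $\prod_{l=0}^Nf(L_0-l)$ kills $\Omega_N(X)$. The roots of this product lie in $\Lambda+\NN$ and have multiplicity at most $\nu$.
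\end{proof}

The system $\EE^\alpha$ is thus eventually constant, and we denote its value by $\EE$.

\begin{defn}
The \emph{width} of $V$ is the least $\delta\in\NN$ for which there exist finitely many orthogonal idempotent endomorphisms $\pi_b$ of the identity functor on discrete modules, with sum $1$, and numbers $h_b\in\CC$, such that every simple module on which $\pi_b\ne0$ has conformal dimension in $h_b+\{0,\dots,\delta\}$.
\end{defn}

The width is finite, since one may take the projections onto the classes of weights modulo $\ZZ$. Fix $(\pi_b,h_b)$ attaining it. By Lemma \ref{lem:E}(iii), we can define idempotents
\[
e_d:=\sum_b\pi_b\,\epsilon_{h_b+d}\in\EE,\qquad e:=e_0+\dots+e_\delta .
\]
A nonzero weight vector generates a module with a simple quotient in which that vector survives. Hence the weights of $\pi_bX$ lie in $h_b+\NN$. It follows that $e_d=0$ for $d<0$, and that $X=\bigoplus_{d\ge0}e_dX$ for every discrete $X$. The $e_d$ are orthogonal, and
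\begin{equation}\label{eq:ed}
a_ne_d=e_{d-n}a_n .
\end{equation}

\begin{lemma}\label{lem:full}
One has $\EE e\EE=\EE$.
\end{lemma}

\begin{proof}
Otherwise the discrete left module $\EE/\EE e\EE$ has a simple subquotient $W$, and $eW=0$. But $e$ acts as the identity on the lowest weight space of $W$.
\end{proof}

\section{The module $Z$}

We now describe coinvariants on $\Ct$ and on $\Cc_m$ in terms of a single bimodule. It is the dual fusion product of Gui and Zhang \cite{GZ1}, which generalizes Li's regular representation \cite{Li}. We include a short algebraic construction.

\subsection{Functionals on the normalization}
For a vector space $A$, let $Z(A)$ be the space of linear maps $\phi\colon M^\bullet\to A$ which vanish on $\Gamma^NM^\bullet$ for some $N$. For $\sigma\in\Gamma$, put $\sigma\phi=-\phi\circ\sigma$.

\begin{proposition}\label{prop:Z}
The space $Z(A)$ has commuting structures of discrete $V$-module, one for each $Q\in Q_\bullet$, such that $\sigma\phi=\sum_Q\sigma_Q\phi$. They are functorial in $A$. For every $k$-fold bimodule $Y$,
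\[
\Hom_\CC\big(\VV(V;M^\bullet\otimes Y)_{\Ct},A\big)=\Hom\big(Y,Z(A)\big),
\]
where the right side consists of homomorphisms of $k$-fold bimodules.
\end{proposition}

\begin{proof}
Let $\eta$ be a section of $(\Vv\otimes\omega_U)^{\boxtimes2}$ on $U\times U$ with poles along the diagonal. In a local coordinate, $\eta$ is a finite sum of terms $a\otimes b\,F(z,w)\,dz\,dw$. The sum of the corresponding terms
\[
\Res_{z=w}F(z,w)\,Y(a,z-w)b\;dz\,dw
\]
does not depend on the coordinate \cite[\S\S19.2--19.3]{FBZ}, so it defines $\mu(\eta)\in\Gamma$. The bracket of $\sigma,\tau\in\Gamma$ is represented by $\mu(\sigma\boxtimes\tau)$.

\smallskip\noindent\textit{Step 1.}
The local formula shows that $\mu(\Gamma^r\boxtimes\Gamma^N)\subset\Gamma^{r+N}$. Hence $\Gamma$ preserves $Z(A)$. By \eqref{eq:RR}, there is a unique action of $\bigoplus_Q\Gamma_Q$ on $Z(A)$ which induces that of $\Gamma$ and for which each vector is killed by $\bigoplus_Q\Gamma^N_Q$ for $N\gg0$. By the same inclusion, the actions at distinct points commute. We obtain fields $Y_Q(a,z)$ on $Z(A)$. For a $1$-form $\beta$ on $U$, the residue theorem shows that $\one\otimes\beta$ acts on $Z(A)$ as $\sum_Q\Res_Q\beta$. Therefore $Y_Q(\one,z)=\mathrm{id}$.

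\smallskip\noindent\textit{Step 2.}
We prove the Jacobi identity. The evaluation map $\Phi\colon M^\bullet\otimes Z(A)\to A$ is $\Gamma$-invariant. For punctures $p,p'$, write $\eta$ near $(p,p')$ as above, and define operators on $M^\bullet\otimes Z(A)$ by summing the terms
\begin{align*}
I_{p,p'}&=\Res_z\Res_wF(z,w)\,Y_p(a,z)Y_{p'}(b,w), & &F\text{ expanded in }\CC(\!(z)\!)(\!(w)\!),\\
I'_{p,p'}&=\Res_w\Res_zF(z,w)\,Y_{p'}(b,w)Y_p(a,z), & &F\text{ expanded in }\CC(\!(w)\!)(\!(z)\!).
\end{align*}
When $\eta$ is expanded at $p'$ in its second variable, the coefficients lie in $\Gamma$. So the image of $\sum_pI_{p,p'}$ lies in $\Gamma(M^\bullet\otimes Z(A))$, and it is killed by $\Phi$. The same holds for $\sum_{p'}I'_{p,p'}$ and for $\mu(\eta)$. Since $I_{p,p'}=I'_{p,p'}$ for $p\ne p'$, we get
\[
\Phi\circ\sum_pJ_p(\eta)=0,\qquad\text{where}\quad J_p(\eta):=I_{p,p}-I'_{p,p}-\mu(\eta)_p .
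\]
The operator $J_p(\eta)$ depends only on the expansion of $\eta$ at $(p,p)$, and the Jacobi identity at $p$ is its vanishing for all $F=z^mw^n(z-w)^l$. Thus $J_{P_i}(\eta)=0$, and so $\sum_QJ_Q(\eta)\phi=0$ for every $\phi\in Z(A)$.

Fix $\phi$, and fix bounds for the degrees of $a,b$ and for the orders of the poles of $F$. By the truncation of the fields, $J_Q(\eta)\phi$ then depends only on a finite jet of $\eta$ at $(Q,Q)$. Since $(\Ct\setminus P_\bullet)^2$ is affine, these jets can be prescribed independently. We prescribe $a\otimes b\,z^mw^n(z-w)^l$ at one point and zero at the others, and obtain the Jacobi identity.

\smallskip\noindent\textit{Step 3.}
A $\Gamma$-invariant map $M^\bullet\otimes Y\to A$ is the same as a $\Gamma$-equivariant map $Y\to\Hom_\CC(M^\bullet,A)$. Since $Y$ is discrete, such a map lands in $Z(A)$. By \eqref{eq:RR}, equivariance for $\Gamma$ is equivalent to equivariance for all the $\Gamma_Q$.
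\end{proof}

The proof applies to any finite set $Q_\bullet$, whether or not its points come in pairs.

\subsection{Functionals on the smoothing}
If $A$ is an $R_m$-module, then so is $Z(A)$. Let $\Inv(A)$ be the set of $\phi\in Z(A)$ such that
\begin{equation}\label{eq:inv}
a^i_n\phi=q_i^n\,\phi\,a^i_n\qquad\text{and}\qquad q_i^n\,a^i_{-n}\phi=\phi\,a^i_{-n}
\end{equation}
for all $i$, all $a\in V$, and all $n\ge0$.

\begin{proposition}\label{prop:inv}
One has $\Hom_{R}\big(\VV(V;M^\bullet)_{\Cc_m},A\big)=\Inv(A)$.
\end{proposition}

\begin{proof}
The left side consists of the maps $\phi\colon M^\bullet\to A$ killed by the chiral Lie algebra of $\Cc_m$. Taking $n\ge m$ in \eqref{eq:node}, we see that this Lie algebra contains the image of $\Gamma^m$. So $\phi\in Z(A)$. By \eqref{eq:RR}, each element \eqref{eq:node} is approximated to any order by a section in the chiral Lie algebra of $\Cc_m$. Hence an element of $Z(A)$ is killed by this Lie algebra if and only if it is killed by the elements \eqref{eq:node}. This is condition \eqref{eq:inv}.
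\end{proof}

\section{Proof of the factorization theorem}

In this section $\omega$ is algebraic.

\subsection{Rational tails}
We will use the following computation twice.

\begin{lemma}\label{lem:tail}
Let $X$ be a discrete module. On $\mathbb P^1$ with coordinate $t$, attach $X$ to $0$, attach $V$ to $1$, and attach the second module structure of $\EE$ to $\infty$, with coordinate $1/t$. The coinvariants are isomorphic to $X$ as a left module, by $x\otimes\one\otimes y\mapsto yx$. The image of $X\otimes V\otimes e_d$ lies in $e_dX$.
\end{lemma}

\begin{proof}
By propagation of vacua \cite[\S10.3]{FBZ}, the point $1$ can be omitted. The chiral Lie algebra of $\mathbb P^1\setminus\{0,\infty\}$ is spanned by the pairs $(a_n,\vartheta(a_n))$. So the relations are $a_nx\otimes y=x\otimes ya_n$. The relation for $L_0$ kills $X_\lambda\otimes\EE\epsilon_\mu$ for $\lambda\ne\mu$. For $x\in X_\mu$ and $y\in\EE_{\lambda,\mu}$, the relations give $x\otimes y=yx\otimes\epsilon_\lambda$. Hence $x\mapsto x\otimes\epsilon_\lambda$, for $x\in X_\lambda$, is inverse to the stated map. The last assertion holds because the isomorphism commutes with the left action of $e_d$.
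\end{proof}

\subsection{Sewing and its inverse}
Put $\mathbb F=\EE^{\otimes k}$. For $d\in\NN^k$, write $e_d=e_{d_1}\otimes\dots\otimes e_{d_k}$. Let $\boldsymbol\delta=(\delta,\dots,\delta)$ and $\mathbf e=e^{\otimes k}=\sum_{d\le\boldsymbol\delta}e_d$.

\begin{theorem}[Factorization theorem]\label{thm:fact}
There are $R_m$-linear maps
\[
\Psi\colon\VV(V;M^\bullet)_{\Cc_m}\rightleftarrows\VV(V;M^\bullet\otimes\mathbb F)_{\Ct}\otimes R_m\ \colon\!\Theta,
\]
compatible as $m$ varies, such that $\Psi(u)=\sum_du\otimes e_d\,q^d$ and both composites equal $\qq^{\,\delta}$. If $\delta>0$, there are modules on a curve with one node for which the cokernel of $\varprojlim\Psi$ is not killed by $q^{\delta-1}$.
\end{theorem}

\begin{proof}
By Propositions \ref{prop:Z} and \ref{prop:inv} and Yoneda's lemma, the first assertion amounts to the construction of maps
\[
\Psi^*\colon\Hom(\mathbb F,Z(A))\rightleftarrows\Inv(A)\ \colon\!\Theta^*
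\]
with both composites equal to $\qq^{\,\delta}$. They must be natural in the $R_m$-module $A$ and independent of $m$, which will be evident from the formulas. By Lemmas \ref{lem:E} and \ref{lem:alg}, $Z(A)$ is a bimodule over the algebra $\mathbb F$.

\smallskip\noindent\textit{Step 1.}
Define $\Psi^*(F)=\sum_dq^dF(e_d)$. The sum is finite, and it lies in $\Inv(A)$ by \eqref{eq:ed}. It corresponds to the stated formula for $\Psi$.

\smallskip\noindent\textit{Step 2.}
Let $\phi\in\Inv(A)$. We claim that
\begin{equation}\label{eq:key}
q^{(c-d)_+}\,x\phi=q^{(d-c)_+}\,\phi x\qquad\text{for all }c,d\in\NN^k\text{ and }x\in e_c\mathbb Fe_d,
\end{equation}
where $(\,\cdot\,)_+$ is the componentwise positive part. As the $k$ bimodule structures commute, it suffices to take $k=1$. Since $L_0\phi=\phi L_0$, each weight component of $\phi$ has equal left and right weights. An element $x\in\EE_{\lambda,\mu}$ is given by a single mode $a_{\mu-\lambda}$. So the component of \eqref{eq:inv} with left weight $\lambda$ and right weight $\mu$ reads $q^{(\lambda-\mu)_+}x\phi=q^{(\mu-\lambda)_+}\phi x$. The $\pi_b$ are central, so $e_c\EE e_d$ lies in the sum of the $\EE_{\lambda,\mu}$ with $\lambda-\mu=c-d$. This proves \eqref{eq:key}. In particular, $e_d\phi=\phi e_d$.

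\smallskip\noindent\textit{Step 3.}
We construct $\Theta^*$. Set
\[
\theta=\sum_{d\le\boldsymbol\delta}q^{\boldsymbol\delta-d}\,e_d\phi\ \in\ \mathbf eZ(A)\mathbf e .
\]
For $c,d\le\boldsymbol\delta$, multiply \eqref{eq:key} by $q^{\boldsymbol\delta-\max(c,d)}$. The result is $q^{\boldsymbol\delta-d}x\phi=q^{\boldsymbol\delta-c}\phi x$, that is, $x\theta=\theta x$. So $\theta$ commutes with $\mathbf e\mathbb F\mathbf e$.

By Lemma \ref{lem:full}, $\mathbb F$ is spanned by the products $xy$ with $x\in\mathbb F\mathbf e$ and $y\in\mathbf e\mathbb F$. We define $\Theta^*(\phi)$ by $xy\mapsto x\theta y$. To see that this is well defined, suppose that $\sum_rx_ry_r=0$. Choose a finite sum of the $e_d$ which is a right unit for all the $y_r$, and write it as $\sum_sx'_sy'_s$ in the same way. Since $y_rx'_s\in\mathbf e\mathbb F\mathbf e$, we have
\[
\sum_rx_r\theta y_r=\sum_{r,s}x_r\,\theta\,(y_rx'_s)\,y'_s=\sum_{r,s}x_ry_r\,x'_s\theta y'_s=0 .
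\]
Thus $\Theta^*(\phi)$ is the unique homomorphism $\mathbb F\to Z(A)$ sending $\mathbf e$ to $\theta$.

\smallskip\noindent\textit{Step 4.}
If $\phi=\Psi^*(F)$, then $\theta=\qq^{\,\delta}F(\mathbf e)$. Hence $\Theta^*\Psi^*=\qq^{\,\delta}$.

For any $\phi\in\Inv(A)$, we have $\mathbf e\,\Psi^*\Theta^*(\phi)=\sum_{d\le\boldsymbol\delta}q^de_d\theta=\qq^{\,\delta}\mathbf e\phi$. It remains to show that $\mathbf e$ acts injectively on $\Inv(A)$. Removing one tensor factor of $\mathbf e$ at a time, we may assume $k=1$. Suppose $e\phi=0$, and let $x\in e_c\EE e_d$ with $c\le\delta$. If $d\le\delta$, then $x\phi=xe_d\phi=0$. If $d>\delta$, then $x\phi=q^{d-c}\phi e_cx=0$ by \eqref{eq:key}. So $e\EE\phi=0$, and Lemma \ref{lem:full} gives $\phi=0$. Hence $\Psi^*\Theta^*=\qq^{\,\delta}$.

\smallskip\noindent\textit{Step 5.}
By the minimality of $\delta$, there is a simple module $W$ with $e_dW=0$ for all $d<\delta$. Let $C$ be a union of two lines. Attach $W$ and $V$ to the line through $Q_-$ as in Lemma \ref{lem:tail}, and attach $W'$ and $V$ to the other line. By that lemma, $\VV(V;M^\bullet\otimes\EE)_{\Ct}$ is the space of coinvariants of $W\otimes W'\otimes V$ on a line, which is nonzero. Also by that lemma, $u\otimes e_d$ has class zero for $d<\delta$. So $\Psi$ is divisible by $q^\delta$, and its cokernel is not killed by $q^{\delta-1}$.
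\end{proof}

\section{Sewing and local freeness}\label{sec:VB}

In this section $V$ is arbitrary. Each condition of the VB theorem implies that $j^*\VV$ is a vector bundle, because a coherent sheaf with a connection is locally free. We assume this from now on, and denote the rank by $\rho$. Let $\overline\VV$ be the image of $\VV$ in $j_*j^*\VV$.

\subsection{Conformal blocks along a smoothing}
The smoothing of $C$ gives a map $\iota\colon\operatorname{Spec}R\to\overline{\mathcal J}{}^\times_{g,n}$, under which the branches of the boundary pull back to the divisors $q_i=0$. Put
\[
\mathcal B=\Hom_R(\iota^*\VV,R),\qquad\BB^\alpha=\Big(\VV\big(V;M^\bullet\otimes(\EE^\alpha)^{\otimes k}\big)_{\Ct}\Big)^\vee .
\]
The $\BB^\alpha$ increase with $\alpha$. By Proposition \ref{prop:inv}, $\mathcal B$ consists of the series in $Z(\CC)\llbracket q_1,\dots,q_k\rrbracket$ which satisfy \eqref{eq:inv}. By Proposition \ref{prop:Z}, $\BB^\alpha$ consists of the families in $Z(\CC)$ described in Lemma \ref{lem:balanced}.

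\begin{lemma}\label{lem:rank}
One has $\dim\BB^\alpha\le\operatorname{rank}_R\mathcal B\le\rho$.
\end{lemma}

\begin{proof}
The second inequality holds because $\mathcal B$ embeds in the dual of $\iota^*\VV[\qq^{-1}]$. For $\lambda\in(\Lambda+\NN)^k$, define $d(\lambda)\in\NN^k$ by subtracting from each $\lambda_i$ the least element of $\Lambda$ congruent to it modulo $\ZZ$. By \eqref{eq:balanced}, sending $(\phi_\lambda)$ to $\sum_\lambda\phi_\lambda q^{d(\lambda)}$ defines a map $\BB^\alpha\otimes R\to\mathcal B$. Suppose that $\sum_r\phi^r\otimes g_r$ lies in its kernel. Taking generalized eigencomponents for the $L^i_0$, we get $\sum_rg_r\phi^r_\lambda=0$ for every $\lambda$. So the map is injective.
\end{proof}

The commuting operators $D_i=q_i\partial_{q_i}-L^i_0$ preserve the relations \eqref{eq:inv}, so they act on $\mathcal B$. The next computation follows \cite[\S6]{TUY}.

\begin{lemma}\label{lem:D}
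The dual connection along $q_i\partial_{q_i}$ acts on $\mathcal B$ as $D_i$, up to a scalar function.
\end{lemma}

\begin{proof}
Away from the nodes, a lift of $q_i\partial_{q_i}$ to $\Cc\setminus P_\bullet$ has the form $q_i\partial_{q_i}+\ell$, where $\ell$ is a power series of vector fields on $U$. At the $i$th node, one lift is $s^i_+\partial_{s^i_+}$. So the expansion of $\ell$ at $Q_\bullet$ is $s^i_+\partial_{s^i_+}$ at $Q^i_+$, plus the expansions of vertical vector fields at the nodes. The latter are series in the elements \eqref{eq:node} with $a=\omega$, and these kill $\mathcal B$.

As $U$ is affine, $\ell$ lifts to a series of sections in $\Gamma$ with components in $\CC\one\oplus\CC\omega$. At each puncture these act as $\ell$ does, up to a scalar. By Proposition \ref{prop:Z}, for $\phi\in\mathcal B$ we therefore have $-\phi\circ\ell_{P_\bullet}=\ell_{Q_\bullet}\phi=-L^i_0\phi$, up to a scalar multiple of $\phi$. Now apply \eqref{eq:conn}.
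\end{proof}

\subsection{Proof of the VB theorem}\label{sec:VBproof}
Choose a reflexive coherent extension $\mathcal G$ of $j^*\VV$, and let $\Delta$ be the boundary divisor. The sheaf $\overline\VV$ is coherent if and only if it lies in $\mathcal G(N\Delta)$ for some $N$. This can be tested at the generic points of $\Delta$.

It is clear that (c) implies (b).

\smallskip\noindent\textit{Step 1: (b) implies (a).}
On an affine chart, $\overline\VV$ is generated by countably many sections. Let $C$ be a very general point of a component of $\Delta$. Then $\mathcal G$ is free at $C$, and the order of the pole of each generator along this component is equal to the order of its pole along $\iota$. By (b) and Lemma \ref{lem:rank}, $\mathcal B$ has rank $\rho$. So the dual of $\iota^*\mathcal G[q^{-1}]$ has a basis whose members take values in $R$ on all the generators. This bounds the orders of the poles.

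\smallskip\noindent\textit{Step 2: construction of the bundle.}
Assume (a). By \S\ref{sec:conn}, the coherent sheaf $\overline\VV$ is preserved by logarithmic vector fields, so $\nabla$ has regular singularities. By \cite[II.5]{Del}, there is a unique locally free extension $\mathcal F\subset j_*j^*\VV$ on which $\nabla$ is logarithmic and whose residues have eigenvalues with real part in $[0,1)$. It does not depend on the local generator of the Hodge line bundle. By uniqueness it is $\mathbb G_m^n$-equivariant, so it descends to $\Mb_{g,n}$.

\smallskip\noindent\textit{Step 3: its fibers.}
Fix $C$. By Lemma \ref{lem:rank} we may assume $\rho>0$. The module $\mathcal B=\Hom_R(\iota^*\overline\VV,R)$ is finitely generated, and
\[
\mathcal B[\qq^{-1}]=\iota^*\mathcal F^\vee[\qq^{-1}].
\]
Both operators in Lemma \ref{lem:D} preserve $\mathcal B$. The scalar by which they differ is thus integral over $R$, and so lies in $R$. Hence the $D_i$ preserve $\iota^*\mathcal F^\vee$, and no two eigenvalues of $D_i$ on the fiber $\mathcal F^\vee_C$ differ by a nonzero integer.

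Let $\mathfrak m$ be the maximal ideal of $R$. In $\iota^*\mathcal F^\vee/\mathfrak m^l\iota^*\mathcal F^\vee$, take the sum of the joint generalized eigenspaces of the $D_i$ for the eigenvalues occurring on $\mathcal F^\vee_C$. Multiplication by $q^d$ shifts eigenvalues by $d$, so this sum maps isomorphically onto $\mathcal F^\vee_C$. In the limit over $l$, we obtain a subspace $H\subset\iota^*\mathcal F^\vee$ which is stable under the $D_i$ and isomorphic to $\mathcal F^\vee_C$.

Let $\phi\in H$ be a joint generalized eigenvector with eigenvalue $-h\in\CC^k$. Since $\phi\in\mathcal B[\qq^{-1}]$, we can write
\[
\phi=\sum_{d\in\ZZ^k}\phi_{h+d}\,q^d,\qquad\phi_{h+d}\in Z(\CC),
\]
with $d$ bounded below. Put $\phi_\lambda=0$ for $\lambda\notin h+\ZZ^k$. The equations $(D_i+h_i)^\rho\phi=0$ and \eqref{eq:inv} say precisely that $(\phi_\lambda)$ satisfies \eqref{eq:balanced} with $\nu=\rho$. So for all large $\alpha$ we get a linear map $H\to\BB^\alpha$. It is injective, because the various $h$ are distinct modulo $\ZZ^k$. By Lemma \ref{lem:rank} it is bijective. Dualizing, we find that the inverse system defining $\VV^{\log}(V;M^\bullet)_C$ is eventually constant, with value $\mathcal F_C$. This proves (c). \qed

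\section{Examples}

\subsection{Proof of the VB corollary}\label{sec:bounded}
If $V$ is $C_2$-cofinite, then $\VV$ is coherent \cite{DGK22}, so it has bounded poles.

Now let $g=0$, and let the $M^i$ be $C_1$-cofinite. This means that the span $C_1(M^i)$ of the vectors $a_{(-1)}x$ with $\deg a>0$ has a finite-dimensional graded complement $N^i$. By the beginning of \S\ref{sec:VBproof}, it suffices to prove that $\VV$ is coherent on families of curves with at most one node. We use Nahm's argument \cite{Nah}.

On such a curve and for $l\ge1$, the line bundle $\omega_C^{1-l}$ has nonnegative degree on each component, so it has no $\mathrm H^1$. Neither does $\omega_C(P_i)$. The graded piece of $\Vv\otimes\omega_C$ in degree $l$ is a sum of copies of $\omega_C^{1-l}$ \cite[\S2.6]{DGT24}. So for $a\in V_l$, locally on the base, there is a section of $\Vv_{\le l}\otimes\omega_C(P_i)$ whose residue at $P_i$ is $a$ modulo multiples of $\one$. It acts as $a_{(-1)}$ on $M^i$, plus operators which raise the total degree by less than $l$. By induction on the degree, $\VV$ is generated by $\bigotimes_iN^i$. \qed

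\subsection{Rational vertex algebras}
Let $V$ be rational. Then $A(V)$ is finite-dimensional, and there are finitely many simple modules, all ordinary \cite{DLM}. Discrete modules are admissible by Lemma \ref{lem:alg}, hence semisimple. The isotypic projections give $\delta=0$, and Lemma \ref{lem:E}(iii) gives $\EE=\bigoplus_WW\otimes W'$, with $e_d$ the identity on the components of degree $d$. So Theorem \ref{thm:fact} contains the factorization and sewing theorems of \cite{DGT24}, and it identifies the fibers of $\VV$ with the logarithmic coinvariants. If $\VV$ is coherent, these fibers have constant dimension by the VB theorem, so $\VV$ is itself a vector bundle. This recovers the VB corollary of \cite{DGT24}.

\subsection{A triplet algebra}
Let $\mathsf F$ be the vertex operator superalgebra generated by odd fields $\psi^\pm$ of degree one, with $\{\psi^+_m,\psi^-_n\}=m\delta_{m+n,0}$ and $\{\psi^\pm_m,\psi^\pm_n\}=0$. Its even part is $V=\mathcal W(2)$, and we denote its odd part by $J$. The algebra $V$ is $C_2$-cofinite. The modules $V$ and $J$ are simple and self-contragredient, of conformal dimensions $0$ and $1$, and the other simple modules have nonintegral conformal dimension \cite{Abe}. The fusion product of $J$ with itself is $V$ \cite{TW}. That is, the conformal blocks of $(J,J,X)$ on $\mathbb P^1$ are $\Hom_V(V,X')$, for every finitely generated module $X$.

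Let $\zeta$ be an odd variable. Let $\mathsf X=\mathsf F\oplus\zeta\mathsf F$ be the $\mathsf F$-module on which $\psi^+_0=\zeta$ and $\psi^-_0=0$, and let $X$ be its odd part. There is an exact sequence
\[
0\to V\to X\to J\to0 .
\]
It does not split, because $X_1$ maps isomorphically onto $J_1$ and $L_1\psi^+_{-1}\one=\pm\zeta$. Hence $\delta=1$ and $e_dX=X_d$. Moreover $\Hom_V(V,X')=0$, and $\Hom_V(X,X')$ is spanned by the composite $X\to J\to X'$.

The contragredient of $\mathsf X$ is again the tensor product of $\mathsf F$ with its two-dimensional lowest weight space. On that space $\psi^-_0=0$, while $\psi_0^+$ sends the odd vector to the even one. So $\mathsf X'$ is $\mathsf X$ with its parity reversed, and $X'$ is isomorphic to the even part of $\mathsf X$.

Let $\BB$ be the space of conformal blocks of $(X,X,X)$ on $\mathbb P^1$. Let $\BB_i\subset\BB$ consist of the blocks which vanish on the submodule $V$ in the $i$th factor.

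\begin{lemma}\label{lem:lines}
The space $\BB$ is a plane, and $\BB_1,\BB_2,\BB_3$ are distinct lines.
\end{lemma}

\begin{proof}
The conformal blocks of $(V,X,X)$ are $\Hom_V(X,X')\cong\CC$, so $\BB_i$ has codimension at most one. Those of $(J,J,X)$ are $\Hom_V(V,X')=0$, so $\BB_i\cap\BB_l=0$ for $i\ne l$. The action of $J\subset\mathsf F$ on $\mathsf X$ gives a nonzero intertwining operator from $J\otimes X$ to $X'$, hence a nonzero block of $(J,X,X)$. Thus $\BB_1\ne0$, and by symmetry all $\BB_i$ are nonzero. The lemma follows.
\end{proof}

Three lines in a plane are the standard obstruction to the local freeness of a reflexive sheaf in toric geometry \cite{Kly}, and they play the same role here.

\begin{theorem}\label{thm:cex}
Let $V=\mathcal W(2)$ and $M^\bullet=(X,X,X,V,V,V)$. The sheaf of conformal blocks $\VV(V;M^\bullet)^\vee$ on $\Mb_{0,6}$ has rank two and is not locally free. Moreover, near some point of the boundary, no locally free quotient of $M^\bullet\otimes\mathcal O$ restricts to the quotient $\VV(V;M^\bullet)$ over smooth curves, whether or not further copies of $V$ are inserted.
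\end{theorem}

\begin{proof}
Let $C$ consist of a central line and three tails, each tail carrying $X$ and $V$ as in Lemma \ref{lem:tail}. As in \S\ref{sec:coinv}, we add a copy of $V$ on the central line. The ring $R=\CC\llbracket q_1,q_2,q_3\rrbracket$ is the completed local ring of $\Mb_{0,6}$ at $C$. Since $\VV$ is coherent, $\mathcal B$ is the completed stalk of $\VV^\vee$.

By Lemma \ref{lem:tail} and propagation of vacua, $\VV(V;M^\bullet\otimes\EE^{\otimes3})_{\Ct}=\BB^\vee$. Theorem \ref{thm:fact} therefore identifies $\mathcal B$ with the set of series
\[
\Phi=\sum_{m\in\ZZ^3}\Phi_m\,q^{-m}\in\BB\otimes R[\qq^{-1}]
\]
such that $\Phi(\Psi(u))\in R$ for all $u$.

First take $u=x_1\otimes x_2\otimes x_3$ with $x_i\in X_{d_i}$, tensored with vacuum vectors. Then $\Psi(u)$ is $q^d$ times the class of $x_1\otimes x_2\otimes x_3$. Integrality on these vectors means that, for each $m$ and $i$, the block $\Phi_m$ vanishes whenever its $i$th argument has weight less than $m_i$. By Proposition \ref{prop:Z}, $\Phi_m$ then vanishes on the submodule generated by such arguments. By the last assertion of Lemma \ref{lem:tail}, it follows that $\Phi_m\circ\Psi$ is divisible by $q^m$. So integrality on these special vectors implies integrality on all $u$.

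Now $X_0$ generates $V$, and $X_0\oplus X_1$ generates $X$. Hence $\Phi\in\mathcal B$ if and only if $\Phi_m=0$ whenever some $m_i\ge2$, and $\Phi_m\in\BB_i$ whenever $m_i=1$.

By Lemma \ref{lem:lines}, there are nonzero $\beta_i\in\BB_i$ with $\beta_1+\beta_2+\beta_3=0$. Put $g_i=q_i^{-1}\beta_i\in\mathcal B$. By the same lemma, no element of $\mathcal B$ involves a monomial $q_i^{-1}q_l^{-1}$. So no element of $\mathfrak m\mathcal B$ involves a monomial $q_i^{-1}$, and $g_1,g_2,g_3$ are linearly independent in $\mathcal B/\mathfrak m\mathcal B$. Since $\mathcal B$ has rank two, it is not free.

Finally, a locally free quotient as in the statement has no torsion, so it is the image of $M^\bullet\otimes\mathcal O$ in $j_*j^*\VV$. This image lies in $\overline\VV$ and contains the classes of the special vectors above. Its dual therefore has completed stalk $\mathcal B$ at $C$, which is not free.
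\end{proof}

\end{document}
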